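# The conductor–discriminant inequality for plane and hyperelliptic curves in every residue characteristic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the conductor of the Jacobian of a smooth plane curve of any degree divides the discriminant of any integral equation for the curve. This answers a question of Sutherland. We prove the stronger inequality for the Artin conductor of the minimal regular model, and determine when equality holds. The same theorem covers hyperelliptic curves of every genus in residue characteristic 2, and curves $y^n=f$, with $f$ separable of degree divisible by $n$, at primes dividing $n$.

## 1. Introduction

Let $R$ be a discrete valuation ring with fraction field $K$, normalized valuation $v$, uniformizer $\pi$, and perfect residue field $k$ of characteristic $p\ge0$. Let $C/K$ be a smooth, projective, geometrically connected curve of genus $g\geq1$. Write $\mathfrak f(C)$ for the conductor exponent of its Jacobian.

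For a regular model $X$ of $C$, let $a(X)=-\operatorname{Art}(X/R)$ be the negative of its Artin conductor. If the geometric special fibre has $\nu(X)$ irreducible components, then
$$a(X)=\mathfrak f(C)+\nu(X)-1$$
(see [Liu, Prop. 1] and [OS, §1]). Put $a(C)=a(X_{\min})$, where $X_{\min}$ is the minimal regular model. The *conductor–discriminant problem* asks whether $a(C)$, or at least $\mathfrak f(C)$, is bounded by the valuation of the discriminant of an integral equation for $C$.

### Previous results

* For minimal Weierstrass equations of elliptic curves, equality holds by the Ogg–Saito formula [Sa]. Liu [Liu] proved the inequality in genus 2.
* Obus and Srinivasan [OS], extending work of Srinivasan, proved it for hyperelliptic curves when $p\ne2$.
* For cyclic covers $y^n=f(x)$ with $p\nmid n$, Kohls [Ko] bounded $\mathfrak f(C)$. Obus, Srinivasan and Stewart [OSS, St] recently bounded $a(C)$.
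* Sutherland asked whether $\mathfrak f(C)\le v(\Delta)$ holds for smooth plane curves; see [BKSW, §5.2] and [BCLS, §6]. In [BKSW] this is obtained for Picard curves with $p\neq2,3$. Even in genus 3, the general inequality is recorded as an expectation by Booker and Sutherland [BS, remark after Prop. 5.2].
* For a *normal* plane model with resolution $X$, Eriksson [Er] showed that $v(\Delta)-a(X)$ is the sum of the local invariants $12p_g+K^2$ of its singularities. Over $\mathbb C$, Enokizono [En] proved $-K^2\le6p_g$ for hypersurface singularities, and a sharp slope inequality for fibrations in plane curves. His work essentially settles the problem for plane curves in equal characteristic zero.

### New results

Fix integers $n\ge2$ and $e\ge1$ with $(n-1)e\ge2$. Let
$$P=y^n+f_1(x_0,x_1)y^{n-1}+\dots+f_n(x_0,x_1),\tag{1}$$
where $f_i\in R[x_0,x_1]$ is homogeneous of degree $ie$. The equation $P=0$ defines a subscheme $Y$ of the total space $T$ of $\mathcal O_{\mathbb P^1}(e)$. It is finite and flat over $\mathbb P^1_R$, and its fibres are geometrically connected of arithmetic genus $(n-1)(ne-2)/2\geq 1$.

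Let $\Delta$ be the irreducible integer polynomial in the coefficients of $P$ that vanishes exactly on singular curves (see §2).

**Theorem A.** *Assume that $R$ is complete, $k$ is algebraically closed of any characteristic, and $\Delta(P)\ne0$. Put $C=Y_K$. Let $\phi:X\to Y$ be the minimal resolution of the normalization of $Y$, and put $\ell=\chi(\omega_Y/\phi_*\omega_X)$. Then $\ell\geq0$ and*
$$v(\Delta(P))\ \ge\ a(X)+4\ell\ \ge\ a(C).$$
*Moreover, $v(\Delta(P))=a(C)$ if and only if $Y$ is normal with at worst rational double points.*

**Corollary B.** *Let $R$ be any discrete valuation ring with perfect residue field.*

1. *If $F\in R[x,y,z]$ is a form of degree $d\ge3$ defining a smooth plane curve $C/K$, then*
$$\mathfrak f(C)\le a(C)\le v(\operatorname{Disc}F).$$
2. *If $y^2+h(x)y=f(x)$ is an integral Weierstrass equation of a smooth curve $C$ of genus $g\ge1$, then*
$$a(C)\le v\big(2^{-4g-4}\operatorname{disc}_{2g+2}(h^2+4f)\big).$$
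3. *If $f\in R[x_0,x_1]$ is a form of degree $m$ divisible by $n$, and $y^n=f$ defines a smooth curve $C$ of positive genus, then*
$$a(C)\le(n-1)\,v(\operatorname{disc}f)+n(m-2)\,v(n).$$

In particular, over a number field, the conductor of a smooth plane curve or a hyperelliptic curve divides the discriminant of every integral equation.

Part 1 answers Sutherland's question. Part 2 is new for $p=2$ and $g\ge3$. Part 3 is new for $p\mid n$ and $n\geq3$. The tame result of [OSS] also allows $f$ to have repeated factors, which we do not treat. In §6 we prove a version for normal models of arbitrary curves with hypersurface singularities.

### Method

Our setup resembles an idea of Schwegele, Stern and Wewers [SSW]. They compare a plane model of a quartic with its stable model through a twist $\omega_X(D)$ of the dualizing sheaf by a vertical divisor, and they identify the resulting linear system by residues. This requires no analysis of ramification, so it also works for $p=2$.

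We make a similar comparison between an arbitrary, possibly non-normal, model (1) and its resolution. It gives
$$v(\Delta)-a(X)=12\ell-D\cdot(2K_X+D).$$
The main work is to show that $D\cdot(2K_X+D)\le8\ell$. Residues lift the differentials on $X$ to a linear system on an ambient threefold, where we prove estimates modelled on the inequalities of Lech [Le] and Northcott [No]. An ambient threefold is also used, over $\mathbb C$, in [En].

### Conventions

The invariants in Corollary B do not change on passing to the completed strict henselization. So **from now on $R$ is complete and $k$ is algebraically closed**. Models are projective and flat over $R$, and dualizing sheaves are relative to $R$. The symbol $\chi$ denotes the alternating sum of lengths of cohomology modules. Pullbacks of divisors are omitted from the notation.

## 2. The discriminant and the twisted dualizing sheaf

We use the following three results.

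**Deligne–Saito [Sa].** For a flat projective family $Z$ of Gorenstein curves, put $\lambda_i(Z)=\det R\Gamma(Z,\omega_Z^{\otimes i})$. For smooth families with geometrically connected fibres there is an isomorphism $\lambda_2\cong\lambda_1^{\otimes13}$, canonical up to sign and compatible with base change. For a Gorenstein model $Z$ of $C$, it carries $\lambda_2(Z)$ onto $\pi^{\operatorname{ord}(Z)}\lambda_1(Z)^{\otimes13}$, which defines an integer $\operatorname{ord}(Z)$. If $Z$ is regular, then $\operatorname{ord}(Z)=a(Z)$.

**Resolution of surfaces [Lip].** The normalization of a model $Y$ has a minimal resolution $\phi:X\to Y$, and $K_X\cdot\Gamma\geq0$ for every contracted curve $\Gamma$. One has $R^1\phi_*\omega_X=0$. The subsheaf $\phi_*\omega_X\subset\omega_Y$ is the same for all resolutions. At a normal point, its colength is $p_g=\operatorname{length}R^1\phi_*\mathcal O_X$. These statements also hold for the local surfaces in §6.

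**Principalization [CP].** A nonzero ideal sheaf on an integral, excellent, regular three-dimensional scheme becomes invertible after finitely many blow-ups in regular centres lying over its non-principal locus.

### The discriminant

Let $U$ be the affine space over $\mathbb Z$ of polynomials (1). Let $\Sigma\subset T\times U$ be the non-smooth scheme of the universal curve. On each of the two standard charts of $T$ it is given by $P=P_x=P_y=0$. These equations solve for the coefficients of $1$, $x$ and $y$. Hence $\Sigma$ is irreducible and smooth over $\mathbb Z$, of dimension $\dim U-1$. It is also proper over $U$.

Over $\mathbb C$, consider the linear system on $T$ spanned by all the monomials in (1) other than $1,x,y$. Its only base point is the origin, and it contains $x^2$ and $y^2$. By Bertini's theorem, it has a monic member $P_0$ whose only singularity is one node.

Thus $\Sigma\to U$ has a finite nonempty fibre, and its image is an irreducible divisor. We write this divisor as $V(\Delta)$, with $\Delta$ a prime element of the factorial ring $\mathcal O(U)$.

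**Lemma 1.** *If $\Delta(P)\neq0$, then $v(\Delta(P))=\operatorname{ord}(Y)$. If moreover the non-smooth scheme $\Sigma_P$ of $Y/R$ is finite, then $v(\Delta(P))=\operatorname{length}\mathcal O_{\Sigma_P}$.*

For plane curves, the first assertion goes back to Deligne; see [Er].

*Proof.* The line bundles $\lambda_1,\lambda_2$ of the universal curve are trivial on $U$. Deligne's isomorphism is therefore multiplication by a unit of $\mathcal O(U)[1/\Delta]$, that is, by $\pm\Delta^b$. Hence $\operatorname{ord}(Y)=b\,v(\Delta(P))$ for an integer $b$ depending only on $n$ and $e$.

Similarly, the derived pushforward of $\mathcal O_\Sigma$ to $U$ is perfect, and acyclic off $V(\Delta)$. Taking its determinant [KM] gives
$$\chi(\mathcal O_\Sigma\otimes^L_{\mathcal O_U}R)=b'\,v(\Delta(P))$$
for a universal integer $b'$. If $\Sigma_P$ is finite, then $P,P_x,P_y$ is a regular sequence at each of its points, so the left side is its length.

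Now take $P=P_0+\pi x_0^{ne}$ over $\mathbb C[[\pi]]$, where $x=x_1/x_0$. This model is regular, and its special fibre has one node. So $\operatorname{ord}(Y)=a(Y)=1$ and $\Sigma_P$ has length 1. This forces $b=b'=1$. ∎

### Comparison with a resolution

In this subsection $Y$ is any Gorenstein model of $C$, with resolution $\phi:X\to Y$. Define a vertical divisor $D$, a sheaf $\mathcal Q$, and integers $\ell,s$ by
$$\phi^*\omega_Y=\omega_X(D),\qquad \mathcal Q=\omega_Y/\phi_*\omega_X,\qquad \ell=\chi(\mathcal Q),\qquad s=D\cdot(2K_X+D).$$

Let $B$ be the local ring of $Y$ at a generic point of $Y_k$, with normalization $\widetilde B$ and conductor $\mathfrak c$. There $\mathcal Q\cong B/\mathfrak c$, and $D$ is defined by $\mathfrak c\subset\widetilde B$. Gorenstein duality gives $\operatorname{length}_B(\widetilde B/\mathfrak c)=2\operatorname{length}_B(B/\mathfrak c)$. So $\phi_*D$ is twice the one-dimensional cycle of $\mathcal Q$. For every line bundle $G$ on $Y$, it follows that
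$$\chi(\mathcal Q\otimes G)=\ell+\tfrac12D\cdot G.\tag{2}$$

**Proposition 2.** $\operatorname{ord}(Y)=a(X)+12\ell-s$.

For normal local complete intersections $Y$ this is Eriksson's formula.

*Proof.* Since $R^1\phi_*\omega_X=0$, we have $\lambda_1(X)=\pi^\ell\lambda_1(Y)$.

To compare the lattices $\lambda_2$, pass through
$$R\Gamma(X,\omega_X^2(D))=R\Gamma(Y,\phi_*\omega_X\otimes\omega_Y).$$
By (2) and Riemann–Roch on $D$, we get $\lambda_2(X)=\pi^b\lambda_2(Y)$ with
$$b=\Big(\ell+\tfrac12D\cdot(K_X+D)\Big)+\Big(D\cdot(2K_X+D)-\tfrac12D\cdot(K_X+D)\Big)=\ell+s.$$
Hence $\operatorname{ord}(Y)=\operatorname{ord}(X)+13\ell-(\ell+s)$. Now apply Saito's theorem. ∎

## 3. The adjoint linear system

Return to the situation of Theorem A, and put $r=n-1$. Let $\rho:W\to\mathbb P^1_R$ be the Hirzebruch surface over $R$ that compactifies $T$, with section at infinity $\sigma$. Let $H$ be the pullback of $\mathcal O_{\mathbb P^1}(1)$, and set
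$$\tau=\sigma+eH,\qquad N=r\tau,\qquad\delta=\tfrac12D\cdot H.$$
We have $Y\sim n\tau$, $Y\cap\sigma=\emptyset$ and $K_W=-2\sigma-(e+2)H$. Therefore
$$\omega_Y=\mathcal O_Y((re-2)H),\qquad \mathcal O_Y(N)=\omega_Y(2H).$$
Also
$$\rho_*\mathcal O_W(N)=\bigoplus_{j=0}^r\mathcal O((r-j)e)\,y^j.$$

Let $J\subset\mathcal O_W$ be the annihilator of $\mathcal Q$. Thus $J\omega_W(Y)$ consists of the forms whose residue along $Y$ is regular on $X$. The scheme $V(J)$ lies in $Y_k$. Put
$$V=H^0(W,N),\qquad\Lambda=H^0(W,J(N)).$$

**Lemma 3.** $H^1(X,\omega_X(jH))=0$ *for $j\ge1$.*

*Proof.* We use Ramanujam's connectedness argument [Ra]. By base change, duality and Nakayama's lemma, it suffices to show that $H^0(X_k,\mathcal O(-jH))=0$.

Suppose that $u$ is a nonzero section. Choose a maximal divisor $0\le Z_1\le X_k$ on which $u$ vanishes, and put $Z_2=X_k-Z_1>0$. Then $u$ gives a section of $\mathcal O_{Z_2}(-jH-Z_1)$ that is nonzero on each reduced component of $Z_2$. Hence
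$$Z_2^2=-Z_1\cdot Z_2\ge jH\cdot Z_2\ge0.$$
By Zariski's lemma, $Z_2^2=0$ and $Z_2$ is a positive rational multiple of $X_k$. But then $H\cdot Z_2>0$, a contradiction. ∎

Let $\mathcal E=\rho_*(J(N))$. Its local sections are the polynomials in $J$ of degree at most $r$ in $y$. For $0\le j\le r$, let $\mathfrak a_j\subset\mathcal O_{\mathbb P^1_R}$ be the ideal of coefficients of $y^j$ in those local sections that have degree at most $j$.

Each $\mathfrak a_j$ contains a power of $\pi$, so we can write $\mathfrak a_j=\pi^{c_j}\mathfrak b_j$ with $\mathfrak b_j$ of finite colength. Multiplication by $y$ shows that $c_0\ge c_1\ge\dots\ge c_r\ge0$.

**Lemma 4.**

1. *$H^i(W,J(N))=0$ for $i>0$, and $\operatorname{length}(V/\Lambda)=\ell+2\delta$.*
2. *$\Lambda$ contains a polynomial that is monic of degree $r$ in $y$, and $\Lambda$ generates $J(N)$.*
3. *$\delta=c_0+\dots+c_{r-1}$ and $\ell\ge0$. If $\ell=0$, then $\mathcal Q=0$.*

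*Proof.* (1) There is an exact sequence
$$0\to\mathcal O_W(-\tau)\to J(N)\to\phi_*\omega_X(2H)\to0,$$
and $R\rho_*\mathcal O_W(-\tau)=0$. So Lemma 3 gives the vanishing. The length is then $\chi(\mathcal Q(2H))$, which is $\ell+2\delta$ by (2).

(2) The same sequence and Lemma 3 give $H^1(\mathbb P^1_R,\mathcal E(-1))=0$. By Castelnuovo–Mumford regularity, $\mathcal E$ is generated by $\Lambda$. Its quotient $\mathfrak a_r$ is thus generated by constants, so $\mathfrak a_r=(\pi^{c_r})$.

We claim that $c_r=0$. Let $O$ be the local ring of $\mathbb P^1_R$ at the generic point of its special fibre. Let $B=O[y]/(P)$, with normalization $\widetilde B$, and let $\theta:B\to O$ take the coefficient of $y^r$. The map $b\mapsto\theta(b\,\cdot)$ identifies $B$ with $\operatorname{Hom}_O(B,O)$. It identifies the conductor $JB$ with $\operatorname{Hom}_O(\widetilde B,O)$. Since $1$ is part of an $O$-basis of $\widetilde B$, some $b\in JB$ has $\theta(b)=1$. This proves the claim.

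Thus $\Lambda$ contains a monic polynomial $u$ of degree $r$. It generates $J(N)$ along $\sigma$. Over an affine chart of $\mathbb P^1_R$, division by $u$ reduces any polynomial in $J$ to a local section of $\mathcal E$. Hence $\Lambda$ generates $J(N)$ on $T$ as well.

(3) Filter $\rho_*\mathcal Q$ by degree in $y$. Since $\mathfrak a_r=\mathcal O$, we obtain
$$\chi(\mathcal Q(iH))=\sum_{j=0}^{r-1}\Big(c_j\big((r-j)e+i-1\big)+\operatorname{colength}\mathfrak b_j\Big).$$
Comparison with (2) gives the formula for $\delta$. Setting $i=0$ writes $\ell$ as a sum of nonnegative terms. If $\ell=0$, then $c_0=0$ because $re\ge2$, and $\mathfrak b_0=\mathcal O$. So $J=\mathcal O_W$. ∎

## 4. Three inequalities

Let $\mu:W'\to W$ be a principalization of $J$. It is a composite of blow-ups in regular centres, so $R\mu_*\mathcal O_{W'}=\mathcal O_W$ and $R\mu_*\omega_{W'}=\omega_W$. Let $Y'$ be the strict transform of $Y$. Define $A$, $E$, $\kappa$ and $M$ by
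$$J\mathcal O_{W'}=\mathcal O(-A),\qquad \mu^*Y=Y'+E,\qquad K_{W'}=K_W+\kappa,\qquad M=N-A.$$
By Lemma 4, $\Lambda$ generates $\mathcal O(M)$. In particular, $M$ is nef on the special fibre.

A triple intersection number on $W'$ is defined whenever one factor is a vertical divisor: one intersects the other two factors on its components. The divisors $A,E,\kappa$ are vertical and lie over $V(J)$. This set has dimension at most one and misses $\sigma$. So we have two rules for computing:

* The product of $A$, $E$ or $\kappa$ with two classes from $W$ is zero.
* In a product containing $A$, $E$ or $\kappa$, we may replace $N$, $Y$, $K_W$ by $reH$, $neH$, $-(e+2)H$ respectively.

Put $\varepsilon=-A^2H=AMH\ge0$. Define
$$\alpha=A(N^2+NM+M^2),\qquad\beta=-A(N+M)K_{W'}.$$
The two rules give
$$\alpha=AM^2+re\,\varepsilon,\qquad\beta=\kappa M^2+(e+2)\varepsilon.\tag{3}$$

### From the surface to the threefold

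**Proposition 5.** $s+8\delta\le\alpha+\beta$.

*Proof.* Let $X'$ be a resolution of $Y'$ that dominates $X$. We first show that
$$E\le A+\kappa.\tag{4}$$
Push forward the residue sequence
$$0\to\omega_{W'}\to\omega_{W'}(Y')\to\omega_{Y'}\to0.$$
Since $R\mu_*\omega_{W'}=\omega_W$, the subsheaf $\mu_*\omega_{W'}(Y')\subset\omega_W(Y)$ is the full preimage of $\mu_*\omega_{Y'}\subset\omega_Y$. The sheaf $\mu_*\omega_{Y'}$ contains the pushforward of $\omega_{X'}$, which is $\phi_*\omega_X$. Hence
$$J\omega_W(Y)\subset\mu_*\omega_{W'}(Y').$$
As $K_{W'}+Y'=\mu^*(K_W+Y)+\kappa-E$, this says that $\mathcal O(-A)\subset\mathcal O(\kappa-E)$, which is (4).

Next, the divisor $N-D=K_X+2H$ on $X$ is nef on the special fibre. On curves contracted by $\phi$, this follows from minimality. Every other component $\Gamma$ has $H\cdot\Gamma\ge1$, and $K_X\cdot\Gamma\ge-2$ by adjunction.

Let $A'$ be the pullback of $A$ to $X'$. Since $J\omega_Y=\phi_*\omega_X$, we have $J\mathcal O_X\subset\mathcal O_X(-D)$. Thus $A'-D$ is effective on $X'$. Intersecting it with the nef class $(N-D)+(N-A')$ gives
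$$D\cdot(2N-D)\le A'\cdot(2N-A').$$
The left side is $D\cdot(2K_X+D+4H)=s+8\delta$. By the projection formula, the right side is
$$A(2N-A)(\mu^*Y-E)=ne\,\varepsilon+EM^2.$$
Using (4), the nefness of $M$, and (3), we conclude that
$$s+8\delta\le ne\,\varepsilon+AM^2+\kappa M^2=\alpha+\beta-2\varepsilon\le\alpha+\beta.\qquad∎$$

### An inequality of Lech type

We degenerate to monomials, following Lech [Le] and Mumford [Mu].

**Proposition 6.** $\alpha\le6\ell+3\delta$.

*Proof.* For $m\ge1$, put $V_m=H^0(W,mN)$ and $\Lambda_m=H^0(W',mM)\subset V_m$.

*Step 1: a bound by colengths.* Filter $\mathcal O_{mA}$ by powers of $\mathcal O(-A)$. Asymptotic Riemann–Roch on $A$ gives
$$\chi(\mathcal O_{mA}(mN))=\sum_{i=0}^{m-1}\chi(\mathcal O_A(mN-iA))=\tfrac16\alpha m^3+O(m^2).$$
Since $mN$ has no higher cohomology on $W'$,
$$\chi(\mathcal O_{mA}(mN))\le\operatorname{length}(V_m/\Lambda_m)+\operatorname{length}H^1(W',mM).$$

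Because $\Lambda$ generates $\mathcal O(M)$, the module $\bigoplus_mH^1(W',mM)$ is finitely generated over $\operatorname{Sym}\Lambda$. It vanishes over $K$, so a single power of $\pi$ kills it. Moreover, $H^1(W',mM)/\pi$ injects into $H^1(W'_k,mM)$, which has dimension $O(m^2)$. Therefore
$$\tfrac16\alpha m^3\le\operatorname{length}(V_m/\Lambda_m)+O(m^2).\tag{5}$$

*Step 2: a bound by an integral.* Let $\Pi$ be the triangle with vertices $(0,0)$, $(re,0)$, $(0,r)$. The monomials $x^iy^j$ with $(i,j)\in m\Pi\cap\mathbb Z^2$ form a basis of $V_m$. Order them first by $j$ and then by $i$.

For $q\in\Pi\cap\mathbb Z^2$, let $w(q)$ be the least valuation of the leading coefficient of an element of $\Lambda$ with leading exponent $q$. Define $w_m$ in the same way for $\Lambda_m$. Filtering by the monomial order gives
$$\sum_q w(q)=\ell+2\delta,\qquad\sum_q w_m(q)=\operatorname{length}(V_m/\Lambda_m).$$
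Also $w(i,j)\ge c_j$, and $w(0,r)=0$ by Lemma 4. Multiplying sections gives
$$w_m(q_1+\dots+q_m)\le w(q_1)+\dots+w(q_m).$$

Let $\varphi:\Pi\to\mathbb R_{\geq0}$ be the lower convex envelope of $w$. Given a lattice point $z\in m\Pi$, choose a convex combination $z/m=\sum t_qq$ with $\sum t_qw(q)=\varphi(z/m)$. Then $z-\sum\lfloor mt_q\rfloor q$ is a lattice point of $m'\Pi$, where $m'=m-\sum\lfloor mt_q\rfloor$ is bounded independently of $m$ and $z$. This point is a sum of $m'$ lattice points of $\Pi$, because lattice polygons have unimodular triangulations. Hence
$$w_m(z)\le m\varphi(z/m)+O(1).$$
Sum over $z$, use (5), and let $m\to\infty$. This gives
$$\alpha\le6\int_\Pi\varphi.\tag{6}$$

*Step 3: estimating the integral.* The row of $\Pi$ at height $j$ has length $b_j=(r-j)e$. Put
$$\varphi_j=\int_0^1\varphi(ub_j,j)\,du,\qquad S_j=\sum_{i=0}^{b_j}w(i,j).$$
Parametrize the strip between rows $j$ and $j+1$ by
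$$(u,t)\mapsto(1-t)(ub_j,j)+t(ub_{j+1},j+1),\qquad 0\le u,t\le1.$$
The Jacobian is $(1-t)b_j+tb_{j+1}$. By convexity, six times the integral of $\varphi$ over this strip is at most
$$(2b_j+b_{j+1})\varphi_j+(b_j+2b_{j+1})\varphi_{j+1}.$$
Sum over the strips, using $b_{j-1}+b_{j+1}=2b_j$ and $\varphi_r=0$. We get
$$6\int_\Pi\varphi\le3b_0\varphi_0+6\sum_{j=1}^{r-1}b_j\varphi_j.$$

For $j<r$, the trapezoid rule for a convex function gives
$$b_j\varphi_j\le S_j-\tfrac12\big(w(0,j)+w(b_j,j)\big)\le S_j-c_j.$$
Finally, $\sum_{j<r}(S_j-c_j)=\ell+\delta$ and $S_0-c_0\ge re\,c_0\ge\delta$. With (6), this yields
$$\alpha\le6(\ell+\delta)-3(S_0-c_0)\le6\ell+3\delta.\qquad∎$$

### An inequality of Northcott type

**Proposition 7.** $\beta\le2\ell+4\delta$.

*Proof.* Since $k$ is infinite and $\Lambda$ generates $\mathcal O(M)$, we can choose $u_1,u_2$, part of an $R$-basis of $\Lambda$, whose common zero scheme $Z\subset W'$ as sections of $\mathcal O(M)$ meets $W'_k$ in finitely many points. At each such point $u_1,u_2,\pi$ is a regular sequence. Thus $Z$ is finite and flat over $R$.

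Consider the two complexes in degrees $-2,-1,0$, with the Koszul differentials of $(u_1,u_2)$:
$$\mathcal K=\big[\mathcal O_W(-N)\to\mathcal O_W^{\,2}\to J(N)\big],\qquad
\mathcal K'=\big[\mathcal O_{W'}(-M)\to\mathcal O_{W'}^{\,2}\to\mathcal O_{W'}(M)\big].$$
The termwise inclusions $\mathcal K\to\mu_*\mathcal K'$ induce a map
$$\psi:R\Gamma(W,\mathcal K)\to R\Gamma(W',\mathcal K'),$$
which is an isomorphism over $K$.

Both sides are free $R$-modules placed in degree zero. For the target, this holds because $\mathcal K'$ resolves $\mathcal O_Z(M)$. For the source, note that $\mathcal O_W$ and $J(N)$ have only $H^0$. The sheaf $\mathcal O_W(-N)$ has only $H^2$, which is free, because
$$R\rho_*\mathcal O_W(-N)=\bigoplus_{j=1}^{r-1}\mathcal O(-je)[-1].$$
So $R\Gamma(W,\mathcal K)$ is an extension of $H^2(W,-N)$ by the free module $\Lambda/(Ru_1+Ru_2)$, placed in degree zero.

It follows that $\psi$ is injective, and hence $\chi(\operatorname{Cone}\psi)\ge0$. We compute this number term by term.

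* In degree $0$, compare both terms with $R\Gamma(W',N)=V$. The contribution is $\ell+2\delta-\chi(\mathcal O_A(N))$.
* In degree $-1$, the contribution is zero.
* In degree $-2$, the contribution is $\chi(\mathcal O_A(-M))$, since $-M=-N+A$.

Therefore
$$\chi(\mathcal O_A(N))-\chi(\mathcal O_A(-M))\le\ell+2\delta.\tag{7}$$

The function $G\mapsto\chi(\mathcal O_A(G))$ is a polynomial of degree at most two, with quadratic part $\frac12AG^2$. By duality on $A$, it is invariant under $G\mapsto K_{W'}+A-G$. These two facts give
$$\chi(\mathcal O_A(G))=\chi(\mathcal O_A)+\tfrac12AG(G-K_{W'}-A).$$
So the left side of (7) equals
$$\tfrac12A(N+M)(N-M-K_{W'}-A)=\tfrac12\beta.\qquad∎$$

## 5. Proofs of the main results

### Proof of Theorem A

Propositions 5, 6 and 7 give $s+8\delta\le8\ell+7\delta$. Since $\delta\geq0$, we have $s\le8\ell$. By Lemma 1 and Proposition 2,
$$v(\Delta(P))=a(X)+12\ell-s\ge a(X)+4\ell.$$
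We have $\ell\ge0$ by Lemma 4, and $a(X)\ge a(C)$ because $X$ dominates $X_{\min}$.

Suppose that $v(\Delta(P))=a(C)$. Then $\ell=0$, so $\phi_*\omega_X=\omega_Y$ by Lemma 4. The conductor of the normalization of $Y$ is therefore trivial, so $Y$ is normal. All its singularities have $p_g=0$ and are Gorenstein, so they are rational double points.

Conversely, suppose that $Y$ is normal with at worst rational double points. Then $D=0$ and $\ell=0$, so $v(\Delta(P))=a(X)$. Moreover $K_X=(re-2)H$ is nef, so $X=X_{\min}$. ∎

### Proof of Corollary B

It remains to identify the discriminants.

*Part 1.* Dividing $F$ by $\pi$ lowers $v(\operatorname{Disc}F)$, so we may assume that $F$ is primitive. Choose a point of $\mathbb P^2(k)$ off the reduction of $F$. After a change of variables in $\mathrm{GL}_3(R)$ and multiplication by a unit, $F$ is monic in $y$. These operations preserve $v(\operatorname{Disc}F)$. Now $F$ has the form (1) with $(n,e)=(d,1)$.

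The classical discriminant is homogeneous and irreducible over $\mathbb Z$, and it detects singularity over every field [De]. Its restriction to monic forms is a dehomogenization, so it is irreducible with zero set $V(\Delta)$. It therefore equals $\pm\Delta$.

*Part 3.* Write $m=ne$. We claim that
$$\Delta(y^n-f)=\pm\, n^{n(m-2)}\operatorname{disc}(f)^{n-1}.\tag{8}$$
The curve is smooth wherever $n\operatorname{disc}(f)$ is invertible. Since $\operatorname{disc}(f)$ is irreducible, the left side of (8) is $c\operatorname{disc}(f)^b$, where $c$ is an integer whose prime factors divide $n$. We determine $b$ and $c$ by Lemma 1.

Over $\mathbb C[[\pi]]$, take $f=(x^2-\pi)f_0(x)$, where $f_0\in\mathbb C[x]$ is separable of degree $m-2$ and $f_0(0)\neq0$. Then $v(\operatorname{disc}f)=1$ and $\Sigma_P$ has length $n-1$. So $b=n-1$.

For a prime $p\mid n$, let $R$ be the ring of Witt vectors of $\overline{\mathbb F}_p$. Choose $f$ with unit discriminant and with a unit coefficient of $x^{m-1}$. Then $\Sigma_P$ has no point with $x=\infty$ or $y=0$, so its coordinate ring is
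$$(R/n)[x,y]/(y^n-f,\ f').$$
Modulo $n$, the polynomial $f'$ has degree $m-2$ and unit leading coefficient. This ring therefore has length $n(m-2)v(n)$. This determines $v(c)$ and proves (8).

*Part 2.* Take $(n,e)=(2,g+1)$. By completing the square, $\Delta(y^2+hy-f)$ and $\operatorname{disc}_{2g+2}(h^2+4f)$ have the same zero set over $\overline{\mathbb Q}$. Both are irreducible over $\mathbb Q$, so their ratio is constant. At $h=0$, the first is $\pm2^{4g}\operatorname{disc}f$ by (8), and the second is $2^{8g+4}\operatorname{disc}f$. So the ratio is $\pm2^{-4g-4}$. ∎

## 6. Normal models of arbitrary curves

For isolated singularities the argument is local and needs no global equation.

**Theorem C.** *Let $S$ be a complete regular local ring of dimension three with algebraically closed residue field, and let $S/(f)$ be a normal surface singularity. On its minimal resolution,*
$$-K^2\le8p_g.$$
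*Consequently, let $Y$ be a normal model of any curve $C$ of positive genus, and suppose that all its local rings have embedding dimension at most three. Then*
$$\operatorname{ord}(Y)\ge a(C)+4\sum_{y\in Y}p_g(Y,y).$$

Over $\mathbb C$, Enokizono's constant 6 is better. Theorem C also holds in positive and mixed characteristic.

*Proof.* We may assume that $p_g>0$, since $K^2=0$ otherwise. Put $W=\operatorname{Spec}S$, and define $J,W',A,E,\kappa$ as before. The ideal $J$ has colength $p_g$. Take $N=0$, so that $M=-A$ is generated by $J$.

The canonical divisor $-D$ of the minimal resolution is nef. So the proof of Proposition 5 gives
$$-D^2\le EA^2\le A^3+\kappa A^2.$$
The number $A^3$ is the Hilbert–Samuel multiplicity $e(J)$. Lech's inequality [Le] states that $e(J)\le3!\operatorname{length}(S/J)$. Thus $A^3\le6p_g$.

Choose $u_1,u_2\in J$ whose zero scheme $Z$, as sections of $\mathcal O(-A)$, meets the closed fibre in finitely many points. Then $Z$ is finite over $S$, of dimension one, and $u_1,u_2$ is a regular sequence in $S$. The map $\psi$ of Proposition 7 becomes
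$$J/(u_1,u_2)\to H^0(Z,\mathcal O_Z(-A)).$$
It is an isomorphism off the closed point. Its source lies in the one-dimensional Cohen–Macaulay ring $S/(u_1,u_2)$, so it has no nonzero submodule of finite length. Hence $\psi$ is injective. The same Euler characteristic computation now gives $\kappa A^2\le2p_g$. This proves the first assertion.

For the second assertion, $Y$ is Gorenstein, and in Proposition 2 we have $\ell=\sum p_g$ and $s=-D^2\le8\ell$. ∎
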